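\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bbR{{\mathbb R}}
\def\cP{{\mathcal P}}

\begin{document}

\title{Distance problems with diffuse pins}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{28A75, 28A80, 42B10}
\keywords{pinned distance problem, projections, dimension}

\begin{abstract}
We prove the pinned form of Falconer's distance conjecture for all uniformly perfect planar sets. More generally, the pins for an arbitrary Borel set may be taken from any fixed set which is flat at no scale, however small its dimension. Marstrand's projection theorem also holds for directions taken from such a set.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

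Two questions of Erd\H os \cite{E}, dating from 1946, ask how often one distance can occur in a finite set and how few distinct distances the set can have. Each has a version in which cardinality is replaced by Hausdorff dimension. Oberlin and Oberlin \cite{OO} took up the first, which concerns the sets
\[
D_t(E,F)=\{(x,y)\in E\times F:|x-y|=t\},\qquad E,F\subset\bbR^d .
\]
If $\dim K=\alpha$, one expects $D_t(K,K)$ to have dimension $2\alpha-1$. Under a regularity hypothesis they proved this upper bound for $\alpha\ge (d+1)/2$. They also showed that for $d\ge4$ sets lying in orthogonal subspaces can reach $2\alpha$.

The second question leads to Falconer's conjecture \cite{F2}: a compact $E\subset\bbR^d$ with $\dim E>d/2$ determines a set of distances of positive Lebesgue measure. This was recently proved by OpenAI \cite{OA}; see also \cite{BIY}. The stronger pinned conjecture, first studied by Peres and Schlag \cite{PS}, asks for one point $y\in E$ such that
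\[
\Delta_y(E)=\{|x-y|:x\in E\}
\]
has Lebesgue measure $|\Delta_y(E)|>0$. As far as we know this is open. It holds when $\dim E>5/4$ in the plane \cite{GIOW} and when $\dim E>\frac d2+\frac14-\frac1{8d+4}$ for $d\ge3$ \cite{DORZ}.

In these results the set of pins is required to have large dimension. Our purpose is to replace that requirement by a condition on its shape. Let $1\le q\le d$. We call a nonempty compact $F\subset\bbR^d$ \emph{$q$-diffuse} if there is $c>0$ such that, for $y\in F$ and $0<R\le1$, the set $F\cap B(y,R)$ is not contained in the $cR$-neighborhood of any affine plane of dimension $q-1$. (The notion comes from \cite{BFKRW}.) The $1$-diffuse sets are the uniformly perfect sets. An Ahlfors regular set of dimension greater than $q-1$ is $q$-diffuse. A self-similar set which lies in no hyperplane is $d$-diffuse, and its dimension can be arbitrarily small. A \emph{doubling measure on $F$} is a probability measure $\omega$ with support $F$ such that $\omega(B(y,2R))\le C\omega(B(y,R))$ for $y\in F$ and $R>0$. Every compact set carries one \cite{VK}.

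\begin{theorem}\label{pins}
Let $E\subset\bbR^d$ be a Borel set, let $F\subset\bbR^d$ be $q$-diffuse, and let $\omega$ be a doubling measure on $F$.

\emph{(a)} If $q\le d/2$ and $\dim E>d-q$, then $|\Delta_y(E)|>0$ for $\omega$-almost every $y$.

\emph{(b)} If $q=d$, then $\dim\Delta_y(E)=\min\{\dim E,1\}$ for $\omega$-almost every $y$. If also $\dim E>1$, then $|\Delta_y(E)|>0$ for $\omega$-almost every $y$.
\end{theorem}

\noindent No regularity is asked of $E$. Both thresholds are sharp. For (b), take $E$ of dimension one and zero length. For (a), let $F$ be a ball in $\bbR^q\times\{0\}$ and let $E=\{(0,v):v\in\bbR^{d-q},\ |v|\in Z\}$, where $Z\subset[1,2]$ is a null set of dimension one. Some hypothesis on the pins is needed in (b), since Falconer's lattice examples have null distance sets and dimension close to $d/2$.

Taking $q=d/2$ and $F\subset E$ gives the following case of the pinned conjecture.

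\begin{corollary}\label{cor}
Suppose that $d$ is even and that $E\subset\bbR^d$ is a Borel set with $\dim E>d/2$. If $E$ contains a $d/2$-diffuse set, then $|\Delta_y(E)|>0$ for some $y\in E$. In particular this holds for every uniformly perfect compact $E\subset\bbR^2$ with $\dim E>1$.
\end{corollary}

\noindent Thus a planar counterexample to the pinned conjecture can contain no uniformly perfect set at all. The corollary covers, for instance, Ahlfors regular sets in all even dimensions and Julia sets of polynomials, which are uniformly perfect \cite{MR}. It does not settle the conjecture for arbitrary sets.

The closest earlier results are planar. Liu \cite{L} finds $y\in F$ with $|\Delta_y(E)|>0$ when $\dim E>1$, $\dim E+\dim F>2$, and $F$ has equal Hausdorff and packing dimensions. Fiedler and Stull \cite{FS1} obtain the dimension formula in (b) for some $y\in F$ when $F$ is Ahlfors regular of dimension greater than one. Liu's regularity hypothesis and ours are not comparable. For Ahlfors regular pins, Theorem \ref{pins} removes the condition $\dim E+\dim F>2$ and allows every positive value of $\dim F$.

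The same estimates give the expected dimension of $D_t$, with a threshold that does not depend on $d$.

\begin{theorem}\label{fibers}
Let $F\subset\bbR^d$ be $d$-diffuse and Ahlfors regular of dimension $\beta$. Let $E\subset\bbR^d$ be compact, with $\dim E=\alpha>1$ and $\mathcal H^\alpha(E)>0$. Then $\dim D_t(E,F)=\alpha+\beta-1$ for all $t$ in a set of positive Lebesgue measure.
\end{theorem}

\noindent When $E=F$ this is the value $2\alpha-1$ considered in \cite{OO}. Unlike the results there, it concerns typical distances and not a prescribed one.

Part (b) of Theorem \ref{pins} is a case of a projection theorem. For a $k\times d$ matrix $y$ put
\[
\pi_y(x,z)=z+yx,\qquad (x,z)\in\bbR^d\times\bbR^k .
\]

\begin{theorem}\label{proj}
Let $\omega$ be a doubling measure on a $kd$-diffuse set of $k\times d$ matrices, and let $E\subset\bbR^{d+k}$ be a Borel set. For $\omega$-almost every $y$ we have $\dim\pi_y(E)=\min\{\dim E,k\}$, and $|\pi_y(E)|>0$ if $\dim E>k$.

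Moreover, there are probability measures $\omega$ supported on compact sets of Minkowski dimension zero for which these conclusions, or those of Theorem \ref{pins}\emph{(b)}, hold for every Borel set $E$.
\end{theorem}

\noindent For Lebesgue measure on the matrices this is the theorem of Marstrand \cite{Mar} and Mattila (see \cite{M}). With $d=k=1$ it says, for example, that Marstrand's theorem is true for almost every slope in the middle-thirds Cantor set. For a general measure of dimension $\beta$ on the slopes, positive length is known when $\dim E+\beta>2$ \cite{F1}, and that condition cannot be relaxed \cite{KM}. Small sets of directions have been treated by Orponen \cite{O} and by Fiedler and Stull \cite{FS2}, but with the regularity imposed on $E$. Theorem \ref{proj} may also be viewed as a counterpart for projections of the Diophantine theorem of Kleinbock, Lindenstrauss, and Weiss \cite{KLW}.

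The proofs, given in \S\ref{proofs}, use Dolgopyat's method \cite{D} in the spirit of Dyatlov and Jin's work on the fractal uncertainty principle \cite{DJ}; see also \cite{BLT}. Fine scales in $x$ are paired with coarse scales in $y$, as in the butterfly algorithm \cite{CDY}, and each pair of scales yields a little cancellation. The new step is to carry out this induction inside the thin slabs around the level sets of $\pi_y$, which turn as $y$ varies, and to measure the cancellation against the mass of each slab. The removal of badly aligned pairs in part (a) is modeled on \cite{GIOW}.

\section{Proofs}\label{proofs}

We begin with notation and two lemmas common to all the proofs. Let $\mu$ be a finite Borel measure on $\bbR^d\times\bbR^k$, supported in a fixed ball, with
\begin{equation}\label{frostman}
\mu(B(w,R))\le R^\alpha\qquad\text{for all $w$ and $R$.}
\end{equation}
Write $\|\mu\|$ for its mass and, for $U\subset\bbR^d$, write $\mu_U$ for its restriction to $U\times\bbR^k$. Let $\omega$ be a doubling measure on a compact set $F$ of $k\times d$ matrices, which we identify with $\bbR^{kd}$. Constants may depend on $d,k,\alpha,\omega$, the ball, and the parameters $\kappa,\epsilon$ below, but not otherwise on $\mu$.

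By \cite[Theorem 2.1]{KRS} there are finite Borel partitions $\cP_0,\cP_1,\dots$ of $F$, each refining the one before, and points $y_P\in P$, such that
\[
F\cap B(y_P,c2^{-j})\subset P\subset B(y_P,C2^{-j}),\qquad P\in\cP_j .
\]
(Take the ratio there to be $1/4$ and use each partition twice.) For $P\in\cP_j$ let $\Gamma(P)$ be $2^{2j}$ times the covariance matrix of $\omega|_P/\omega(P)$. If $F$ is $q$-diffuse, then
\begin{equation}\label{eigen}
\text{the sum of the $kd-q+1$ smallest eigenvalues of $\Gamma(P)$ is at least $c$.}
\end{equation}
Indeed, this sum is $2^{2j}$ times the least mean square distance from $P$ to an affine $(q-1)$-plane. For any such plane, $P$ contains a ball of $F$ of radius comparable to $2^{-j}$ whose distance from the plane is at least $c2^{-j}$. By doubling, that ball has measure comparable to $\omega(P)$.

Fix $0<\kappa\le1/20$ and $0<\epsilon<1$. For a large integer $n$, let $N$ be the power of two with $N/2<n\le N$, and put
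\[
\ell=\lfloor N^\kappa\rfloor,\quad m=\lfloor\sqrt\ell\rfloor,\quad T=\lfloor n/\ell\rfloor,\quad \gamma=N^{-1/2},\quad \varrho=2^{\ell-n}.
\]
As $n\to\infty$, the number $2^{-m}$ decays faster than any power of $n$, while $m/\ell\to0$ and $\gamma T/\ell\to\infty$.

For $0\le r\le T$, a \emph{cube of generation $r$} is a dyadic cube in $\bbR^d$ of side $2^{r\ell-n-m}$. Thus generation $0$ is the finest. The \emph{children} of a cube of generation $r+1$ are the $2^{d\ell}$ cubes of generation $r$ inside it. We write $x_a$ for the lower corner of a cube $a$, and $x_r$ for the lower corner of the cube of generation $r$ containing $x$. Let $P_r(y)$ be the cell of $\cP_{r\ell}$ containing $y$, and put $y_r=y_{P_r(y)}$. Let
\[
\Lambda=\{\lambda\in\bbR^k:2^{n-1}\le|\lambda|\le2^{n+1}\}.
\]
For $\lambda\in\Lambda$, $P\in\cP_{r\ell}$, and $\xi\in\bbR^d$ define
\[
\chi_P(\xi)=\Big|\frac1{\omega(P)}\int_P e^{i\lambda\cdot y_{r+1}\xi}\,d\omega(y)\Big| .
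\]
Then $\chi_P$ is even, $\chi_P\le1$, and $\chi_P(0)=1$. The number $2(1-\chi_P(\xi))$ is the least mean square distance on $P$ from $e^{i\lambda\cdot y_{r+1}\xi}$ to a unimodular constant. So the triangle inequality gives
\begin{equation}\label{bohr}
\chi_P(\xi),\ \chi_P(\xi')\ge1-\gamma\quad\Longrightarrow\quad\chi_P(\xi-\xi')\ge1-4\gamma .
\end{equation}

Fix $y\in F$ and $r<T$. A family $A$ of children of one cube of generation $r+1$ is \emph{coherent} if it has the following two properties.
\begin{itemize}
\item[(i)] There are points $(x^a,z^a)\in\operatorname{supp}\mu$ with $x^a\in a$, one for each $a\in A$, at which the values of $\pi_y$ differ from one another by at most $4\varrho$.
\item[(ii)] For some $\lambda\in\Lambda$ we have $\chi_{P_r(y)}(x_a-x_{a'})\ge1-4\gamma$ for all $a,a'\in A$.
\end{itemize}
Let $U$ be a cube of generation $T$ and let $\sigma\ge0$. We call $(U,y)$ \emph{$\sigma$-sparse} if, for all but at most $\epsilon T$ values of $r$, every coherent family of cubes of generation $r$ in $U$ has at most $2^{(\sigma+\epsilon)\ell}$ members.

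Finally, let $\varphi$ be a real even Schwartz function on $\bbR^k$ with $\hat\varphi=1$ on $B(0,1)$ and $\hat\varphi=0$ outside $B(0,2)$. Put $\varphi_n=2^{kn}\varphi(2^n\cdot)$ and $\psi_n=\varphi_n-\varphi_{n-1}$, so that $\hat\psi_n$ is bounded and supported in $\Lambda$.

\begin{lemma}\label{main}
For large $n$ there are measurable functions $g_U(y,t)\ge0$, indexed by the cubes of generation $T$, such that
\[
\sum_U\iint g_U(y,t)\,dt\,d\omega(y)\le Cn^{-10}\|\mu\|
\]
and such that, whenever $(U,y)$ is $\sigma$-sparse,
\[
|(\pi_y\mu_U)*\psi_n(t)|\le C2^{(k+\sigma-\alpha+5d\epsilon)n}+g_U(y,t),\qquad t\in\bbR^k .
\]
\end{lemma}

\begin{proof}
Write $\eta_r=y_{r+1}-y_r$, so that $|\eta_r|\le C2^{-r\ell}$. We use two approximations to $\pi_{y_r}(x,z)$:
\[
p_r=z+y_0x+\sum_{i<r}\eta_ix_i,\qquad u_r=z+y_0x+\sum_{i<r}\eta_ix_{i+1}.
\]
The first will be the phase and the second will define the slabs. Since $|x-x_i|\le C2^{i\ell-n-m}$, for large $n$ we have
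\begin{equation}\label{approx}
|\pi_y(x,z)-p_T-(y-y_T)x_T|\le CT2^{-n-m},\qquad |u_T-p_T|\le\varrho/2 .
\end{equation}
Fix $\lambda\in\Lambda$. For a cube $Q$ of generation $r$ and $s\in\bbR^k$, put
\[
f_r(Q,y,s)=\int_{\{|u_r-s|\le\varrho\}}e^{i\lambda\cdot p_r}\,d\mu_Q .
\]
This depends on $y$ only through $P_r(y)$. If $Q$ has generation $r+1$, then $u_{r+1}=u_r+\eta_rx_Q$ on all of $Q$, while $p_{r+1}=p_r+\eta_rx_a$ on the child $a$. Hence
\begin{equation}\label{rec}
f_{r+1}(Q,y,s+\eta_rx_Q)=\sum_a e^{i\lambda\cdot\eta_rx_a}f_r(a,y,s),
\end{equation}
the sum being over the children of $Q$.

We compare $f_r$ with weights $M_r$ defined by a parallel recursion. Let $M_0(Q,y,s)=\mu_Q\{|u_0-s|\le\varrho\}$, and let
\begin{equation}\label{weights}
M_{r+1}(Q,y,s+\eta_rx_Q)=\max_a\sum_{a'}\chi_{P_r(y)}(x_a-x_{a'})\,M_r(a',y,s).
\end{equation}
Here $a'$ runs over the children of $Q$, and $a$ runs over the children with $M_r(a,y,s)>0$. If there are none, the maximum is $0$. By induction, $M_r$ depends on $y$ only through $P_r(y)$, and $M_r(Q,y,s)>0$ exactly when $\mu_Q\{|u_r-s|\le\varrho\}>0$. In particular $f_r=0$ wherever $M_r=0$, and we interpret $0/0$ as $0$.

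Our first claim is that
\begin{equation}\label{energy}
\mathcal E_r:=\sum_Q\iint\frac{|f_r(Q,y,s)|^2}{M_r(Q,y,s)}\,ds\,d\omega(y)\le C\varrho^k\|\mu\|,\qquad 0\le r\le T .
\end{equation}
This is clear for $r=0$, because $|f_0|\le M_0$. For the inductive step, fix $Q$ of generation $r+1$, a cell $P\in\cP_{r\ell}$, and $s$. For $y\in P$ the numbers $f_a=f_r(a,y,s)$ and $M_a=M_r(a,y,s)$ do not depend on $y$, and neither does the right side $M$ of \eqref{weights}. The average over $y\in P$ of the squared modulus of \eqref{rec} is therefore at most
\[
\sum_{a,a'}|f_a||f_{a'}|\,\chi_P(x_a-x_{a'})
\le\sum_a\frac{|f_a|^2}{M_a}\sum_{a'}\chi_P(x_a-x_{a'})M_{a'}
\le M\sum_a\frac{|f_a|^2}{M_a}.
\]
For the first inequality we used $2|f_a||f_{a'}|\le|f_a|^2M_{a'}/M_a+|f_{a'}|^2M_a/M_{a'}$. Divide by $M$, multiply by $\omega(P)$, integrate in $s$, and sum over $P$ and $Q$. The translation by $\eta_rx_Q$ does not affect the integral in $s$, so we obtain $\mathcal E_{r+1}\le\mathcal E_r$. This proves \eqref{energy}.

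Our second claim is that, if $(U,y)$ is $\sigma$-sparse and
\[
\Sigma=\Sigma(U,y,s)=\{(x,z):x\in U,\ |u_T-s|\le\varrho\},
\]
then
\begin{equation}\label{small}
M_T(U,y,s)\le e^{-\epsilon\gamma T}\mu(\Sigma)+2^{(\sigma-\alpha+4d\epsilon)n}.
\end{equation}
Fix $U$, $y$, and $s$. On a cube $Q\subset U$ of generation $r$ the function $u_T-u_r$ is constant. Let $s_Q$ be $s$ minus this constant, so that the part of $\Sigma$ above $Q$ is given by $|u_r-s_Q|\le\varrho$. If $r\ge1$ and $\mu_Q(\Sigma)>0$, choose a child $Q^*$ at which the maximum defining $M_r(Q,y,s_Q)$ is attained. Then $\mu_{Q^*}(\Sigma)>0$. Writing $Q_r(x)$ for the cube of generation $r$ containing $x$ and unwinding \eqref{weights}, we find
\begin{equation}\label{product}
M_T(U,y,s)=\int_\Sigma\ \prod_{r=0}^{T-1}\chi_{P_r(y)}\big(x_r-x_{Q_{r+1}(x)^*}\big)\,d\mu(x,z).
\end{equation}
For $Q$ of generation $r+1$ with $\mu_Q(\Sigma)>0$, let $A(Q)$ consist of the children $a$ with $\mu_a(\Sigma)>0$ and $\chi_{P_r(y)}(x_a-x_{Q^*})\ge1-\gamma$. This family is coherent: (i) follows from \eqref{approx} and (ii) from \eqref{bohr}.

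The points for which $Q_r(x)\notin A(Q_{r+1}(x))$ for more than $\epsilon T$ values of $r$ contribute at most $(1-\gamma)^{\epsilon T}\mu(\Sigma)$ to \eqref{product}. For any other point, descend from $U$ to $Q_0(x)$. By sparseness there are at most $2^{(\sigma+\epsilon)\ell}$ choices at each step, apart from at most $2\epsilon T$ steps at which there are at most $2^{d\ell}$. The positions of those steps can be chosen in at most $2^T$ ways. So, up to a null set, these points lie above at most
\[
2^T\,2^{(\sigma+\epsilon)\ell T}\,2^{2d\epsilon\ell T}
\]
cubes of generation $0$. The part of $\Sigma$ above such a cube has diameter at most $C\varrho$, and hence measure at most $C\varrho^\alpha$. Since $\ell T\le n$ and both $T$ and $\ell$ are $o(n)$, this gives \eqref{small}.

It remains to pass from $f_T$ to $\pi_y\mu_U$. Put $s=t-(y-y_T)x_U$. In
\[
(\pi_y\mu_U)*\psi_n(t)=\int\psi_n\big(t-\pi_y(x,z)\big)\,d\mu_U
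\]
we replace the integrand by $\psi_n(s-p_T)$. By \eqref{approx} the error has $L^1(dt)$ norm at most $CT2^{-m}\|\mu_U\|$. Next we restrict the integral to $\Sigma$. Off $\Sigma$ we have $|s-p_T|\ge\varrho/2=2^{\ell-n-1}$, so this error has $L^1(dt)$ norm at most $C2^{-\ell}\|\mu_U\|$. By Fourier inversion, what remains has modulus at most
\[
C\int_\Lambda|f_T(U,y,s)|\,d\lambda .
\]
Let $\delta=2^{-(k+1)\ell}$. If $(U,y)$ is $\sigma$-sparse, then \eqref{small} gives
\[
|f_T|\le\delta\frac{|f_T|^2}{M_T}+\frac{M_T}{\delta}
\le\Big(\delta\frac{|f_T|^2}{M_T}+\frac{e^{-\epsilon\gamma T}}{\delta}\mu(\Sigma)\Big)+2^{(\sigma-\alpha+5d\epsilon)n}.
\]
Define $g_U$, for all $y$, to be the sum of the moduli of the two errors and of $C$ times the integral over $\Lambda$ of the expression in parentheses. We have $|\Lambda|\varrho^k\le C2^{k\ell}$ and $\int\mu(\Sigma)\,ds=C\varrho^k\|\mu_U\|$. Thus, by \eqref{energy},
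\[
\sum_U\iint g_U\,dt\,d\omega\le C\Big(T2^{-m}+2^{-\ell}+2^{k\ell}\delta+2^{k\ell}\delta^{-1}e^{-\epsilon\gamma T}\Big)\|\mu\| .
\]
As $\gamma T/\ell\to\infty$, this is at most $Cn^{-10}\|\mu\|$.
\end{proof}

The second lemma is what we use to limit the size of coherent families. For $P\in\cP_{r\ell}$ and $r\ell\le j\le(r+1)\ell$, let $\Gamma_{P,j}$ be the average of $\Gamma(P')$ over the cells $P'\in\cP_j$ in $P$, with weights $\omega(P')/\omega(P)$.

\begin{lemma}\label{variance}
There is $c_0\in(0,1)$ with the following property. Let $P\in\cP_{r\ell}$ and $r\ell\le j\le(r+1)\ell$. If $\xi$ is the difference of two points in a cube of generation $r+1$, and $|\xi|\le c_02^{j-n}$, then
\[
1-\chi_P(\xi)\ge\tfrac14\,2^{-2j}\big\langle\Gamma_{P,j}(\lambda\otimes\xi),\lambda\otimes\xi\big\rangle-C2^{-m}.
\]
\end{lemma}

\begin{proof}
Replacing $y_{r+1}$ by $y$ in the definition of $\chi_P$ changes the phase by at most $C2^n\cdot2^{-(r+1)\ell}\cdot2^{(r+1)\ell-n-m}=C2^{-m}$. If $c_0$ is small, then $\theta(y)=\lambda\cdot y\xi$ varies by at most $1$ on each $P'\in\cP_j$. With $y,y'$ drawn independently from $\omega|_{P'}/\omega(P')$ we therefore have
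\[
|\mathbb Ee^{i\theta(y)}|^2=\mathbb E\cos\big(\theta(y)-\theta(y')\big)\le1-\tfrac12\operatorname{Var}\theta .
\]
So $|\mathbb Ee^{i\theta}|\le1-\frac14\operatorname{Var}\theta$. Averaging over $P'\subset P$ completes the proof.
\end{proof}

{\it Proof of Theorem \ref{pins}:} We start with (b), for which we work with general $k$ and assume only that
\begin{equation}\label{nonflat}
\text{all eigenvalues of $\Gamma(P)$ are at least $c(j+1)^{-1/4}$ for $P\in\cP_j$.}
\end{equation}
By \eqref{eigen} this holds when $F$ is $kd$-diffuse. Take $\kappa=1/20$.

Let $a,a'$ be children of a cube of generation $r+1$, and suppose that $\xi=x_a-x_{a'}$ satisfies $|\xi|\ge2^{r\ell-n}$. The least $j$ with $|\xi|\le c_02^{j-n}$ lies in $[r\ell,(r+1)\ell]$ when $n$ is large. Lemma \ref{variance} then gives
\[
1-\chi_P(\xi)\ge cN^{-1/4}-C2^{-m}>4\gamma .
\]
So a coherent family has at most $C2^{dm}\le2^{\epsilon\ell}$ members, and every pair $(U,y)$ is $0$-sparse. Only $2^{o(n)}$ cubes of generation $T$ carry mass. Summing Lemma \ref{main} over them and renaming $\epsilon$, we obtain for every $\epsilon>0$ and all large $n$
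\begin{equation}\label{key}
|(\pi_y\mu)*\psi_n|\le C2^{(k-\alpha+\epsilon)n}+g_{n,y},\qquad
\int\|g_{n,y}\|_1\,d\omega(y)\le Cn^{-10}\|\mu\| .
\end{equation}

Suppose that $\alpha>k$, and take $\epsilon<\alpha-k$. Outside a fixed ball the function $(\pi_y\mu)*\psi_n$ has $L^1$ norm $O(2^{-n})$. So \eqref{key} shows that $\sum_n\|(\pi_y\mu)*\psi_n\|_1<\infty$ for $\omega$-almost every $y$. For such $y$ the functions $(\pi_y\mu)*\varphi_n$ converge in $L^1$, and $\pi_y\mu$ is absolutely continuous.

Suppose next that $\alpha\le k$. Let $H_{n,y}$ be the union of the dyadic cubes in $\bbR^k$ of side $2^{-n}$ whose $\pi_y\mu$-measure exceeds $2^{-(\alpha-2\epsilon)n}$. Choose a Schwartz function $\zeta\ge0$ with $\zeta\ge1$ on $[-1,1]^k$ and with $\hat\zeta$ supported in $B(0,1)$. Then $b=1_{H_{n,y}}*2^{kn}\zeta(2^n\cdot)$ is at least $1$ on $H_{n,y}$, and
\[
\|b\|_\infty\le C,\qquad\|b\|_1\le C2^{(\alpha-2\epsilon-k)n},\qquad b=b*\varphi_n .
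\]
Write $\varphi_n=\varphi_{n_0}+\sum_{n_0<i\le n}\psi_i$ with $n_0=\lfloor\sqrt n\rfloor$. By \eqref{key},
\[
\pi_y\mu(H_{n,y})\le\int b\,d\pi_y\mu\le C\|b\|_1\big(2^{kn_0}+n2^{(k-\alpha+\epsilon)n}\big)+C\sum_{i>n_0}\|g_{i,y}\|_1 .
\]
The $\omega$-integral of the right side is $O(n^{-4})$. By the Borel--Cantelli lemma, for $\omega$-almost every $y$ the measure $\pi_y\mu$ has lower local dimension at least $\alpha-2\epsilon$ almost everywhere. Letting $\epsilon\to0$ along a sequence, we conclude:
\begin{equation}\label{conclusion}
\begin{gathered}
\text{for $\omega$-almost every $y$, $\pi_y\mu$ is absolutely continuous if $\alpha>k$,}\\
\text{and vanishes on sets of dimension less than $\alpha$ if $\alpha\le k$.}
\end{gathered}
\end{equation}

Now take $k=1$ and $0<\alpha<\dim E$. Frostman's lemma gives a nonzero measure $\mu_0$, compactly supported in $E$, with $\mu_0(B(x,R))\le R^\alpha$. Let $\mu$ be its image under $x\mapsto(x,-|x|^2/2)$. Then \eqref{frostman} holds, and on the support of $\mu$
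\begin{equation}\label{lift}
2\pi_y(x,z)=|y|^2-|x-y|^2 .
\end{equation}
Applying \eqref{conclusion} along a sequence $\alpha\uparrow\dim E$ gives (b); the upper bound for $\dim\Delta_y(E)$ holds because $x\mapsto|x-y|$ is Lipschitz.

We turn to (a). Construct $\mu_0$ and $\mu$ in the same way, with $\alpha>d-q\ge q$, and put
\[
\sigma=d-q-1,\qquad\kappa=\min\{1,\alpha-q\}/20 .
\]
The sum in \eqref{eigen} is a concave function of the matrix, so \eqref{eigen} holds for $\Gamma_{P,j}$ too. Hence there is a $q$-dimensional subspace $V_{P,j}\subset\bbR^d$, with orthogonal projection $\Pi_{P,j}$, such that
\begin{equation}\label{subspace}
\langle\Gamma_{P,j}\xi,\xi\rangle\ge c\,|\Pi_{P,j}\xi|^2 .
\end{equation}

Fix $N$, and let $\bar x$ be the lower corner of the dyadic cube of side $2^{-m}$ containing $x$. Call $P\in\cP_{r\ell}$ \emph{bad for $x$} if $\bar x$ is within $N^{-1/8}$ of $y_P+V_{P,j}$ for some $j\in[r\ell,(r+1)\ell]$. Let $B_N^y$ be the set of $x$ for which more than $N/\ell^2$ of the cells $P_r(y)$, $0\le r<N/\ell$, are bad. The $R$-neighborhood of a $q$-plane has $\mu_0$-measure at most $CR^{\alpha-q}$. So Markov's inequality gives, for every $y$,
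\begin{equation}\label{bad}
\mu_0(B_N^y)\le C\ell^2N^{-(\alpha-q)/8}\le CN^{-(\alpha-q)/40}.
\end{equation}
For $N/2<n\le N$ the cubes of generation $T$ have side at most $2^{-m}$. Each of them is thus either contained in $B_N^y$ or disjoint from it.

We claim that $(U,y)$ is $\sigma$-sparse if $U$ is disjoint from $B_N^y$ and $n$ is large. As $N/\ell^2+2\le\epsilon T$, it suffices to consider a coherent family $A$ of generation $r\ge2$ in $U$ for which $P=P_r(y)$ is not bad for the points of $U$. Put $v=\bar x-y_P$, where $x\in U$. Let $r\ell\le j\le(r+1)\ell$, and let $a,a'\in A$ be such that $\xi=x_a-x_{a'}$ has length at most $c_02^{j-n}$. By (ii), Lemma \ref{variance}, and \eqref{subspace},
\begin{equation}\label{one}
|\Pi_{P,j}\xi|\le CN^{-1/4}2^{j-n}.
\end{equation}
By (i) and \eqref{lift},
\[
\big|(x^a-x^{a'})\cdot\big(\tfrac12(x^a+x^{a'})-y\big)\big|\le4\varrho\le4\cdot2^{-\ell}2^{j-n}.
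\]
The first factor on the left differs from $\xi$ by $O(2^{-m}2^{j-n})$, and the second differs from $v$ by $O(2^{-m})$. Therefore
\begin{equation}\label{two}
|\xi\cdot v|\le C2^{-m}2^{j-n}.
\end{equation}
The vector $v$ is bounded and has distance at least $N^{-1/8}$ from $V_{P,j}$. So \eqref{one} and \eqref{two} place $\xi$ within $CN^{-1/8}2^{j-n}$ of the subspace $(V_{P,j}+\bbR v)^\perp$, which has dimension $\sigma$.

Let $L=\lfloor\frac18\log_2N\rfloor$. We have shown that any subset of $\{x_a:a\in A\}$ of diameter at most $c_02^{j-n}$ can be covered by $C2^{\sigma L}$ sets of diameter at most $c_02^{j-L-n}$. Apply this with $j=(r+1)\ell$, then with $j=(r+1)\ell-L$, and so on while $j\ge r\ell$. The final sets contain at most $C2^{dm}$ corners each. Thus $A$ has at most
\[
C2^{dm}\big(C2^{\sigma L}\big)^{\ell/L+1}\le2^{(\sigma+\epsilon)\ell}
\]
members, and the claim is proved.

Fix a large power of two $N_0$. For $n\ge N_0$ let $\mu_n^y$ be the restriction of $\mu$ to the points whose $x$-coordinate lies in none of the sets $B_{N'}^y$, where $N'$ runs over the powers of two in $[N_0,N]$. Then $\mu_n^y$ is a sum of measures $\mu_U$ with $(U,y)$ $\sigma$-sparse. Since $1+\sigma-\alpha<0$, Lemma \ref{main} with small $\epsilon$ gives, as in part (b),
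\[
\sum_n\|(\pi_y\mu_n^y)*\psi_n\|_1<\infty\qquad\text{for $\omega$-almost every $y$.}
\]
The measures $\mu_n^y$ decrease to a limit $\mu^y$. The functions $h_n=(\pi_y\mu_n^y)*\varphi_n$ satisfy
\[
\|h_n-h_{n-1}\|_1\le\|(\pi_y\mu_n^y)*\psi_n\|_1+C\|\mu_{n-1}^y-\mu_n^y\| ,
\]
and the last terms have sum at most $C\|\mu\|$. So $h_n$ converges in $L^1$, and its limit is a density for $\pi_y\mu^y$. By \eqref{bad}, $\|\mu-\mu^y\|\to0$ as $N_0\to\infty$. Hence $\pi_y\mu$ is absolutely continuous for $\omega$-almost every $y$. In view of \eqref{lift}, this completes the proof of Theorem \ref{pins}.

\medskip

{\it Proof of Theorem \ref{fibers}:} Since $F$ is Ahlfors regular, $\dim(E\times F)=\alpha+\beta$. The inequality $\dim D_t(E,F)\le\alpha+\beta-1$ for almost every $t$ then follows from the standard bound for level sets of Lipschitz functions \cite[Theorem 7.7]{M}.

For the reverse inequality, let $\omega$ be normalized $\mathcal H^\beta$ measure on $F$. Let $\mu_0$ be a Frostman measure on $E$ with exponent $\alpha$, and lift it to $\mu$ as above. Fix $0<\epsilon<\alpha-1$. If $Q\subset\bbR^d$ is a dyadic cube of side $2^{-j}$, then $\|(\pi_y\mu_Q)*\varphi_j\|_\infty\le C2^{(1-\alpha)j}$. Apply \eqref{key} to $\mu_Q$ for each $n>j$, with $j$ large. We find that the density of $\pi_y\mu_Q$ is at most
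\[
C2^{(1-\alpha+\epsilon)j}+g_{Q,y},\qquad\text{where }\int\|g_{Q,y}\|_1\,d\omega(y)\le Cj^{-9}\mu_0(Q).
\]
Let $Q'$ be another dyadic cube of side $2^{-j}$. Using \eqref{lift} and integrating over $y\in Q'$, we see that the image of $\mu_0|_Q\times\omega|_{Q'}$ under $|x-y|^2$ has a density $H_{Q,Q'}$ with
\[
H_{Q,Q'}\le C_12^{(1-\alpha-\beta+\epsilon)j}+g_{Q,Q'},\qquad\sum_{Q,Q'}\|g_{Q,Q'}\|_1\le Cj^{-9}.
\]
Where $H_{Q,Q'}$ exceeds twice the first term on the right, it is at most $2g_{Q,Q'}$. So, apart from a set of pairs $(x,y)$ of $\mu_0\times\omega$-measure $O(j^{-9})$, the cubes $Q\ni x$ and $Q'\ni y$ of side $2^{-j}$ satisfy
\begin{equation}\label{local}
H_{Q,Q'}(|x-y|^2)\le2C_12^{(1-\alpha-\beta+\epsilon)j}.
\end{equation}
By the Borel--Cantelli lemma, almost every pair satisfies \eqref{local} for all large $j$.

Let $H$ be the density of the image of $\mu_0\times\omega$ under $|x-y|^2$, and disintegrate $\mu_0\times\omega=\int\nu_\tau H(\tau)\,d\tau$. For almost every $\tau$ with $H(\tau)>0$, the probability measure $\nu_\tau$ is carried by $D_{\sqrt\tau}(E,F)$, and $\nu_\tau(Q\times Q')=H_{Q,Q'}(\tau)/H(\tau)$ for all $Q,Q'$. By \eqref{local}, the lower local dimension of $\nu_\tau$ is at least $\alpha+\beta-1-\epsilon$ almost everywhere. The set $\{H>0\}$ has positive measure and does not depend on $\epsilon$. Letting $\epsilon\to0$ along a sequence completes the proof.

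\medskip

{\it Proof of Theorem \ref{proj}:} The first assertion follows from \eqref{conclusion}, applied to Frostman measures on $E$ along a sequence $\alpha\uparrow\dim E$.

For the second, note that the proof of \eqref{conclusion} used only \eqref{nonflat} and the fact that the $\cP_j$ are nested finite partitions into cells of positive measure and diameter $O(2^{-j})$. Define integers $j_1=1$ and $j_{i+1}=j_i+1+\lfloor\frac1{10}\log_2i\rfloor$, and put
\[
Z=\Big\{\sum_ie_i2^{-j_i}:e_i\in\{0,1\}\Big\}.
\]
Since $j_{i+1}-j_i\to\infty$, the set $F=Z^{kd}$ has Minkowski dimension zero. Let $\omega$ be the measure on $F$ under which all the digits are independent and uniformly distributed. Let $\cP_j$ be the partition determined by the digits with $j_i\le j$. If $j_i\le j<j_{i+1}$ and $P\in\cP_j$, then $\Gamma(P)$ is a multiple of the identity, with eigenvalue at least
\[
\tfrac14\,2^{-2(j_{i+1}-j)}\ge\tfrac1{16}\,i^{-1/5}\ge\tfrac1{16}\,(j+1)^{-1/4}.
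\]
So \eqref{nonflat} holds. Thus \eqref{conclusion} holds for $\omega$, and with it the stated conclusions for projections and, when $k=1$, for pinned distances.

\end{document}
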